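\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\law}{\mathcal L}
\newcommand{\T}{\mathcal T}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\KL}[2]{H(#1\,|\,#2)}

\title{\textbf{Two-level concentration and polynomial decoupling\\
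for unconditional log-concave vectors}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two dimension-free concentration theorems for an arbitrary
unconditional log-concave random vector $X$. In isotropic position, $X$
satisfies Talagrand's two-level inequality for the product exponential
measure. For every polynomial $Q$, the centered $L_p$ norm of $Q(X)$ is
bounded by the $L_p$ norm of $\ip{\nabla Q(X)}{X'}$, where $X'$ is an
independent copy of $X$ and the constant depends only on the degree.
The second theorem is the optimal concentration conjectured by Lata\l a
and Wojtaszczyk, for polynomials, with no restriction on the tails or on
the dependence of the magnitudes. Both proofs let two independent copies
trade a perturbation of their law while their sum stays fixed.
Consequences include an infimum convolution inequality, a concentration
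bound for suprema of linear forms, and a decoupling inequality for
quadratic forms with dependent coordinates.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Given a random vector $X$ in $\R^d$ and $p\ge1$, put
\[
 \norm{t}_{X,p}=\norm{\ip{t}{X}}_p\qquad(t\in\R^d),
\]
and let $Z_p(X)$ be the convex body with this support function.
Lata\l a and Wojtaszczyk~\cite{LW} conjectured that every symmetric
log-concave $X$ satisfies
\begin{equation}\label{eq:LW}
 \Prob(X\in A)\ge\tfrac12\quad\Longrightarrow\quad
 \Prob\bigl(X\notin A+CZ_p(X)\bigr)\le e^{-p}
\end{equation}
with a universal $C$. In terms of functions, the deviations of $f(X)$ at
probability $e^{-p}$ should be at most a multiple of
$\sup_x\norm{\nabla f(x)}_{X,p}$, as they are for linear $f$.

Concentration of this kind and Sudakov minoration are the two ingredients
of the lower bounds in generic chaining. Bednorz, Martynek and Meller
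proved the minoration for unconditional log-concave vectors, first under
negative association of the magnitudes~\cite{BMM1} and then without that
assumption~\cite{BMM2}. This paper concerns the other ingredient.

The model case is a vector of independent symmetric exponential
variables. There $Z_p(X)$ is comparable to $\sqrt p\,B_2^d+pB_1^d$, and
\eqref{eq:LW} is the two-level inequality of Talagrand~\cite{Tal91}; see
also Maurey~\cite{Maurey} and Bobkov and Ledoux~\cite{BL}. Product
measures and uniform measures on $\ell_r$ balls were treated
in~\cite{LW}. Bobkov and Nazarov~\cite{BN} showed that linear forms of an
isotropic unconditional log-concave vector are dominated by those of the
exponential vector, and Lata\l a~\cite{Latala} obtained corresponding
moment bounds for norms.

For general functions less is known. Klartag~\cite{Klartag} and
Cordero-Erausquin and Gozlan~\cite{CEG} proved Poincar\'e inequalities
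for unconditional measures with logarithmic losses or with weights.
Mikulincer and Zadik~\cite{MZ} removed the loss. The
Kannan--Lov\'asz--Simonovits conjecture was then proved in full by
Bizeul, Klartag and Lehec~\cite{BKL}, by Balasubramanian and
Kasiviswanathan~\cite{BK}, and by Song and Zhang (see~\cite{BK}). These
results give the enlargement $pB_2^d$. For subgaussian log-concave
measures the logarithmic Sobolev inequality of~\cite{OpenAI} gives
$\sqrt p\,B_2^d$. Zhang~\cite{Zhang} compared weak and strong moments of
arbitrary norms; that comparison does not bound the centered moments.

\subsection{The main results}

We call $X$ \emph{unconditional} if its law is unchanged by every
reflection in a coordinate hyperplane. The Euclidean and maximum norms
are written $|\cdot|_2$ and $|\cdot|_\infty$. The letters $c,C$ denote
positive universal constants, and $C_k$ depends only on $k$. Their
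values may change from line to line.

\begin{theorem}[Two-level concentration]\label{thm:two-level}
Let $X$ be an unconditional log-concave vector in $\R^d$ with
$\E X_i^2=1$ for all $i$. If $f$ is Lipschitz, and
$|\nabla f|_\infty\le c$ and $|\nabla f|_2^2\le P$ almost everywhere, then
\begin{equation}\label{eq:laplace}
 \log\E e^{f(X)-\E f(X)}\le CP.
\end{equation}
Consequently, for every Borel set $A$ and every $p>0$,
\begin{equation}\label{eq:two-level}
 \Prob(X\in A)\,
 \Prob\bigl(X\notin A+C\sqrt p\,B_2^d+CpB_1^d\bigr)\le e^{-p}.
\end{equation}
\end{theorem}

Thus, up to a constant, the exponential vector is the least concentrated
member of the class, for all sets at once. The second theorem uses the
moments of $X$ itself in place of the exponential ones.

\begin{theorem}[Decoupling of polynomials]\label{thm:poly}
Let $X$ be an unconditional log-concave vector in $\R^d$, and let
$X',X^1,X^2,\ldots$ be independent copies of it. For every polynomial $Q$
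of degree at most $k$ and every $p\ge1$,
\begin{equation}\label{eq:poly}
 \norm{Q(X)-\E Q(X)}_p\le C_k\norm{\ip{\nabla Q(X)}{X'}}_p.
\end{equation}
Consequently,
\begin{equation}\label{eq:poly-full}
 \norm{Q(X)-\E Q(X)}_p\le C_k\sum_{j=1}^k
 \norm{\ip{\E\nabla^jQ(X)}{X^1\otimes\cdots\otimes X^j}}_p.
\end{equation}
\end{theorem}

The right side of \eqref{eq:poly} is the $L_p$ norm of
$\norm{\nabla Q(X)}_{X,p}$. So this is the bound predicted by
\eqref{eq:LW}, with an average in place of the supremum. The polynomial
need not be multilinear or homogeneous.

We do not prove \eqref{eq:LW} in full, even for unconditional vectors.
Theorem~\ref{thm:two-level} covers all sets but uses the largest possible
centroid body. Theorem~\ref{thm:poly} uses the exact centroid body but
covers only polynomials. Neither proof relies on the recent results
quoted above.

\subsection{The proof mechanism}

We first observe the signs of $X$ through a noisy channel. The
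conditional law $\gamma$ has the same magnitudes as $X$, and its
potential has gained a little strict convexity in every coordinate.

Let $\nu$ be a perturbation of $\gamma$ with relative entropy $D$. The
sum of the two components has the same law under $\nu\otimes\gamma$ and
under $\gamma\otimes\nu$. We can therefore move from the first law to the
second along straight lines
\[
 \xi_t=\xi_0-tu,\qquad \eta_t=\eta_0+tu\qquad(0\le t\le1).
\]
Log-concavity keeps the entropy at most $D$, so $\xi_t$ and $\eta_t$
remain almost independent. The velocity of $\xi_t$ is controlled by the
convexity of the potential at $\eta_t$. The gradient of a function at
$\xi_t$ thus cannot select the coordinates in which that convexity is
weak. This control degenerates at the ends of the time interval. A
polynomial is determined by its values on any subinterval, and
Theorem~\ref{thm:poly} follows.

For general functions we add an independent noise with law $w_M$ and
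exponential tails, and prove two opposite estimates. If
$\nu\propto e^f\gamma$ with $f$ as in Theorem~\ref{thm:two-level}, then
\begin{equation}\label{eq:roadmap}
 \tfrac34D-CP\le\KL{\nu*w_M}{\gamma*w_M}\le\tfrac12(D+1).
\end{equation}
The lower bound is Theorem~\ref{thm:retained} and holds for every
log-concave law. The upper bound is Proposition~\ref{prop:destroyed}. It
holds because the exchange displacement is dominated by an independent
copy, and the noise hides such displacements however long they are.
Together the two bounds give $D\le C(P+1)$.

\section{Preliminaries}\label{sec:preliminaries}

We write $\KL\nu\gamma$ for relative entropy, $\law(Y)$ for the law of
$Y$, and $\gamma_f$ for the probability measure proportional to
$e^f\gamma$. We use the chain rule, the convexity of relative entropy,
and the inequality
\begin{equation}\label{eq:DV}
 \int g\,d\nu\le\KL\nu\gamma+\log\int e^g\,d\gamma.
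\end{equation}
For a multiple of an indicator it gives
\begin{equation}\label{eq:event}
 \nu(B)\le\frac{\KL\nu\gamma+\log2}{\log(1/\gamma(B))}.
\end{equation}

\subsection{Joint tails and noisy signs}

From now on $X$ is unconditional and log-concave with $\E X_i^2=1$, and
$\mu$ is its law. In Theorem~\ref{thm:poly} this normalization is reached
by discarding vanishing coordinates and rescaling the others. Then $\mu$
has a density.

\begin{definition}
A probability measure $\gamma$ on $\R^d$ with density $e^{-V}$ is
\emph{admissible} if
\begin{gather}
 V(x)-\sum_i\log\cosh(x_i/16)\quad\text{is convex},\label{eq:A1}\\
 \gamma\{x:|x_i|\ge r_i\text{ for all }i\}
   \le\exp\Bigl(-\tfrac12\sum_ir_i\Bigr)\qquad(r\in\R_+^d).\label{eq:A2}
\end{gather}
The value $V=+\infty$ is allowed, and no symmetry is required.
\end{definition}

Products of admissible laws are admissible. Writing a nondecreasing
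function as a mixture of indicators of half-lines, we see that
\eqref{eq:A2} implies
\begin{equation}\label{eq:product}
 \int\prod_i\varphi_i(|x_i|)\,d\gamma(x)
 \le\prod_i\int_0^\infty\varphi_i(m)\,\tfrac12e^{-m/2}\,dm
\end{equation}
for nonnegative nondecreasing $\varphi_i$. The next lemma is a form of
the estimate of Bobkov and Nazarov~\cite{BN}.

\begin{lemma}[Joint tails]\label{lem:tails}
The law $\mu$ satisfies \eqref{eq:A2}.
\end{lemma}

\begin{proof}
Fix $r\in\R_+^d$. The vector of magnitudes is log-concave, so
$G(s)=\Prob(|X_i|\ge sr_i\text{ for all }i)$ is log-concave on
$[0,\infty)$, and $G(0)=1$. Let $g_i$ be the density of $X_i$.
Two-dimensional marginals have bounded densities, so
\[
 1-G(s)=2s\sum_ir_ig_i(0)+o(s)\qquad(s\downarrow0).
\]
Hence $\log G(1)\le-2\sum_ir_ig_i(0)$. A density of variance one has
supremum at least $1/\sqrt{12}$, and $g_i$ is largest at zero.
\end{proof}

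Put $\rho(x)=\tanh(x/16)$. Given $X$, form a random set
$S\subset\{1,\ldots,d\}$ by including each $i$ independently with
probability $|\rho(X_i)|$. Let $\sigma_i$ be the sign of $X_i$ for
$i\in S$, and a new independent symmetric sign for $i\notin S$. Given
$X$, the $\sigma_i$ are then independent with means $\rho(X_i)$.

\begin{lemma}[Conditioning on noisy signs]\label{lem:signs}
The vector $\sigma$ is uniform on $\{-1,1\}^d$ and independent of
$(S,(|X_i|)_i)$. The conditional law of $X$ given $\sigma$ is
\begin{equation}\label{eq:posterior}
 \gamma^\sigma(dx)=\prod_i\bigl(1+\sigma_i\rho(x_i)\bigr)\,\mu(dx).
\end{equation}
It is admissible, and its magnitudes have the same joint law as those
of $X$.
\end{lemma}

\begin{proof}
Given the magnitudes and $S$, the signs of $X$ are uniform, and hence so
is $\sigma$. This proves the independence and the statement about
magnitudes. Lemma~\ref{lem:tails} then gives \eqref{eq:A2}. Bayes' formula
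gives \eqref{eq:posterior}. Finally, \eqref{eq:A1} follows from
$1\pm\rho(x)=e^{\pm x/16}/\cosh(x/16)$.
\end{proof}

\subsection{Inputs from the literature}

Four classical results are used without proof. Write $h$ for
differential entropy.

\begin{proposition}[Displacement concavity of entropy]\label{input:mccann}
Let $Y_0,Y_1$ be random vectors in $\R^d$ with densities, finite second
moments and finite entropies. Couple them optimally for the quadratic
cost. Then
\[
 h\bigl((1-t)Y_0+tY_1\bigr)\ge(1-t)h(Y_0)+th(Y_1)\qquad(0\le t\le1).
\]
\end{proposition}

This is due to McCann~\cite{McCann}. Optimal couplings can be chosen
measurably in a parameter \cite[Corollary~5.22]{Villani}.

Define the two-level cost and its transport cost by
\[
 \psi(z)=\sum_i\min\{z_i^2,|z_i|\},\qquad
 \T(\nu,\nu')=\inf\E\psi(Y-Y'),
\]
where the infimum is over couplings of $\nu$ and $\nu'$. The function
$\psi(x-y)^{1/2}$ is a metric. Therefore
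$\T(\nu,\nu'')\le2\T(\nu,\nu')+2\T(\nu',\nu'')$. Let $\lambda_L$ be the
law on $\R^d$ with independent coordinates of density $e^{-|z|/L}/(2L)$.

\begin{proposition}[Transport for the exponential measure]\label{input:talagrand}
For every probability measure $\nu$ on $\R^d$,
$\T(\nu,\lambda_{128})\le C\KL\nu{\lambda_{128}}$.
\end{proposition}

This is Talagrand's inequality~\cite{Tal96}, after rescaling.

\begin{proposition}[Polynomials in independent signs]\label{input:cube}
Let $\sigma,\sigma'$ be independent and uniform on $\{-1,1\}^d$, and let
$F(\sigma)=\sum_I\widehat F(I)\prod_{i\in I}\sigma_i$. Then
\begin{equation}\label{eq:bonami}
 \sum_I2^{-|I|}\widehat F(I)^2\le\norm{F(\sigma)}_{3/2}^2.
\end{equation}
If $F$ has degree at most $k$ and $p\ge1$, then
\begin{equation}\label{eq:cube-decoupling}
 C_k^{-1}\norm{F-\E F}_p
 \le\Bigl\|\sum_i\sigma_i'\,\partial_iF(\sigma)\Bigr\|_p
 \le C_k\norm{F-\E F}_p.
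\end{equation}
\end{proposition}

The first inequality is Bonami's~\cite{Bonami}. For the second, the
$L_p$ norm of a multilinear polynomial of degree $k$ is comparable to the
sum of the $L_p$ norms of its fully decoupled homogeneous parts; see
Kwapie\'n~\cite{Kwapien} or \cite[Chapter~3]{PG}. Apply this to $F-\E F$
and, conditionally on $\sigma'$, to the middle term.

\begin{proposition}[Moment growth]\label{input:CW}
If $Y$ is log-concave, $Q$ is a polynomial of degree at most $k$, and
$1\le p\le r$, then $\norm{Q(Y)}_r\le(Cr/p)^k\norm{Q(Y)}_p$.
\end{proposition}

See Carbery and Wright \cite[Theorem~7]{CW}.

\section{Exchange of two independent copies}\label{sec:exchange}

For a convex function $V$ and $0\le t\le1$, denote its Jensen gap by
\[
 j_t^V(a,b)=(1-t)V(a)+tV(b)-V\bigl((1-t)a+tb\bigr).
\]

\begin{lemma}[Interpolation with a fixed sum]\label{lem:interpolation}
Let $\gamma_1,\gamma_2$ be log-concave laws on $\R^d$ with densities
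$e^{-V_1},e^{-V_2}$, and put $\pi=\gamma_1\otimes\gamma_2$. Let
$\pi_0,\pi_1$ have bounded densities with respect to $\pi$. Suppose that
the sum of the two components has the same law under $\pi_0$ and $\pi_1$.
Then there is a coupling $(\xi_0,\eta_0)\sim\pi_0$,
$(\xi_1,\eta_1)\sim\pi_1$ with $\xi_0+\eta_0=\xi_1+\eta_1$ for which the
law $\pi_t$ of $(\xi_t,\eta_t)=(1-t)(\xi_0,\eta_0)+t(\xi_1,\eta_1)$
satisfies
\begin{equation}\label{eq:interpolation}
 \KL{\pi_t}\pi+\E j_t^{V_2}(\eta_0,\eta_1)
 \le(1-t)\KL{\pi_0}\pi+t\KL{\pi_1}\pi\qquad(0\le t\le1).
\end{equation}
\end{lemma}

\begin{proof}
Under $\pi_0$ and $\pi_1$ the second moments, the expectations of $V_1$
and $V_2$, and the differential entropies are finite. Sample the common
sum $\Sigma$. Given $\Sigma$, couple the two conditional laws of the
first component optimally for the quadratic cost. The map
$(\xi,\eta)\mapsto(\xi+\eta,\xi)$ preserves volume, so
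\[
 \KL{\pi_t}\pi=-h(\Sigma)-h(\xi_t\,|\,\Sigma)
                +\E V_1(\xi_t)+\E V_2(\eta_t).
\]
The first term is constant in $t$. The second lies below its chord by
Proposition~\ref{input:mccann}, and the third by convexity of $V_1$. The
last lies below its chord by exactly $\E j_t^{V_2}(\eta_0,\eta_1)$.
\end{proof}

\begin{corollary}[The exchange coupling]\label{cor:exchange}
Let $\gamma$ be admissible, let $\nu$ have a bounded density with respect
to $\gamma$, and put $D=\KL\nu\gamma$. There is a coupling
$(\xi_0,\eta_0)\sim\nu\otimes\gamma$,
$(\xi_1,\eta_1)\sim\gamma\otimes\nu$ with
\[
 u:=\xi_0-\xi_1=\eta_1-\eta_0,\qquad
 \KL{\pi_t}{\gamma\otimes\gamma}\le D\quad(0\le t\le1).
\]
Moreover, with $m_i=\max\{|\eta_{0,i}|,|\eta_{1,i}|\}$,
\begin{equation}\label{eq:exchange-cost}
 |u_i|\le2m_i,\qquad \E\sum_iu_i^2e^{-m_i/8}\le2^{11}D.
\end{equation}
\end{corollary}

\begin{proof}
The sum has law $\nu*\gamma$ at both ends, and both ends have relative
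entropy $D$. Apply Lemma~\ref{lem:interpolation}. The second derivative
of $\log\cosh(x/16)$ is at least $2^{-8}e^{-|x|/8}$. Hence \eqref{eq:A1}
gives
\[
 j_{1/2}^V(\eta_0,\eta_1)\ge\sum_i\frac{u_i^2}{8}\,2^{-8}e^{-m_i/8},
\]
and the expectation of the left side is at most $D$ by
\eqref{eq:interpolation}.
\end{proof}

\section{Entropy retained under exponential noise}\label{sec:retained}

This section uses log-concavity alone. Put $\jb z=\sqrt{1+z^2}$ and
\[
 U(z)=\jb z-\jb z^{1/2}\qquad(z\in\R).
\]
The function $r-\sqrt r$ has derivative at least $1/2$ on $[1,\infty)$,
and its second derivative is $r^{-3/2}/4$. Therefore
\begin{equation}\label{eq:U-convex}
 U''(z)\ge\frac{z^2}{4\jb z^{7/2}}+\frac1{2\jb z^3}
        \ge\frac1{4\jb z^{3/2}}.
\end{equation}
Let $w$ be the law on $\R^d$ with independent coordinates of density
proportional to $e^{-U}$, and let $w_M$ be its dilation by $M$. The
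square-root correction gives a segment of length $\ell$ near the origin
a Jensen gap of order at least $\sqrt\ell$. This produces the factor
$t^{1/4}$ below.

\begin{lemma}\label{lem:one-dim}
Let $a,b\in\R$, $0<t\le1/2$ and $|\theta|\le1/16$. Put $\delta=t(b-a)$
and $z=a+\delta$. Then
\begin{equation}\label{eq:one-dim}
 |\theta\delta|\le j_t^U(a,b)+t^{1/4}j_{1/2}^U(a,b)+\phi_t(\theta,z),
\end{equation}
where
$\phi_t(\theta,z)=\min\{\jb z/4,\ 90\,t^{1/4}\theta^2\jb z^{3/2}\}$.
If $Z$ has density proportional to $e^{-U}$, then
\begin{equation}\label{eq:one-dim-laplace}
 \log\E e^{\phi_t(\theta,Z)}\le Ct^{1/4}\theta^2.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $|\delta|>4\jb z$. Both $a=z-\delta$ and
$b=z+(1-t)\delta/t$ have modulus at least $3|\delta|/4$. Hence
\[
 j_t^U(a,b)\ge U(3|\delta|/4)-U(z)
 \ge\tfrac12\bigl(3|\delta|/4-\jb z\bigr)\ge|\delta|/4,
\]
which proves \eqref{eq:one-dim} in this case.

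Now suppose that $|\delta|\le4\jb z$. Then $|\theta\delta|\le\jb z/4$.
Every $y$ between $a$ and $b$ satisfies
$\jb y\le\jb z+|\delta|/t\le5\jb z/t$. By \eqref{eq:U-convex},
\[
 j_{1/2}^U(a,b)\ge\frac{\delta^2}{32t^2}\Bigl(\frac t{5\jb z}\Bigr)^{3/2}
 \ge\frac{\delta^2}{360\sqrt t\,\jb z^{3/2}}.
\]
The inequality between arithmetic and geometric means gives
$|\theta\delta|\le t^{1/4}j_{1/2}^U(a,b)+90\,t^{1/4}\theta^2\jb z^{3/2}$.
This completes the proof of \eqref{eq:one-dim}.

Finally, $e^\phi\le1+\phi e^\phi$ for $\phi\ge0$, so
\[
 \E e^{\phi_t(\theta,Z)}
 \le1+90\,t^{1/4}\theta^2\,\E\bigl[\jb Z^{3/2}e^{\jb Z/4}\bigr].
\]
The last expectation is finite.
\end{proof}

\begin{theorem}[Slow perturbations survive the noise]\label{thm:retained}
Let $\gamma$ be any log-concave law with a density on $\R^d$. Let $f$ be
bounded and $C^1$, with $|\nabla f|_\infty\le1/576$ and
$|\nabla f|_2^2\le P$. Then
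\[
 \KL{\gamma_f*w}{\gamma*w}\ge\tfrac34\KL{\gamma_f}\gamma-CP.
\]
\end{theorem}

\begin{proof}
Write $D=\KL{\gamma_f}\gamma$ and $D'=\KL{\gamma_f*w}{\gamma*w}\le D$.
Let $\pi=\gamma\otimes w$ and $\pi_0=\gamma_f\otimes w$. Define $\pi_1$ by
taking as its density with respect to $\pi$ the conditional expectation
of $d\pi_0/d\pi$ given the sum. Then $\pi_0$ and $\pi_1$ give the sum the
same law, and $\KL{\pi_1}\pi=D'$. Take the coupling of
Lemma~\ref{lem:interpolation}, and put
\[
 u=\eta_1-\eta_0,\qquad
 J(t)=\E\sum_ij_t^U(\eta_{0,i},\eta_{1,i}),\qquad
 \Delta(t)=\E f(\xi_0)-\E f(\xi_t).
\]
The function $\Delta$ is $C^1$, with $\Delta(0)=0$ and
$\Delta'(t)=\E\ip{\nabla f(\xi_t)}u$.

The logarithm of $d\pi_0/d\pi$ equals $f(\xi)$ up to a constant, and its
mean under $\pi_0$ is $D$. Thus
$\KL{\pi_t}{\pi_0}=\KL{\pi_t}\pi-D+\Delta(t)$. Inequality
\eqref{eq:interpolation} now gives
\begin{equation}\label{eq:gibbs}
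 \KL{\pi_t}{\pi_0}+J(t)+t(D-D')\le\Delta(t),\qquad J(1/2)\le D.
\end{equation}

Let $0<t\le1/2$. Apply \eqref{eq:one-dim} in each coordinate, with
$a=\eta_{0,i}$, $b=\eta_{1,i}$ and $\theta=36\,\partial_if(\xi_t)$.
Summing and taking expectations, we obtain
\[
 36t\Delta'(t)\le J(t)+t^{1/4}D
   +\E\sum_i\phi_t\bigl(36\,\partial_if(\xi_t),\eta_{t,i}\bigr).
\]
Under $\pi_0$ the second component has law $w$ and is independent of the
first. By \eqref{eq:DV} and \eqref{eq:one-dim-laplace}, the last
expectation is at most $\KL{\pi_t}{\pi_0}+Ct^{1/4}P$. With
\eqref{eq:gibbs} this yields
\begin{equation}\label{eq:ode}
 36t\Delta'(t)\le\Delta(t)+t^{1/4}(D+CP).
\end{equation}
Equivalently, $(t^{-1/36}\Delta(t))'\le\frac1{36}t^{-7/9}(D+CP)$. Since
$\Delta(t)=O(t)$ at zero, integration gives
$\Delta(t)\le\frac18t^{1/4}(D+CP)$. Finally, \eqref{eq:gibbs} at $t=1/2$
shows that $D-D'\le2\Delta(1/2)\le\frac14(D+CP)$.
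\end{proof}

\section{Dominated displacements and entropy loss}\label{sec:destroyed}

Throughout this section $\gamma$ is admissible. For $v,\eta\in\R^d$ put
\[
 q(v,\eta)=\sum_iv_i^2e^{-|\eta_i|/8}.
\]
This quantity barely restricts $v$ in the coordinates where $\eta$ is
large. If $\eta$ is close in law to $\gamma$, however, those coordinates
are hard to locate. The next lemma makes this precise by the second
moment method, as used in the detection of sparse signals~\cite{IS}.

\begin{lemma}[Hiding a dominated displacement]\label{lem:hiding}
Let $(v,\eta)$ be a random pair with $|v_i|\le2|\eta_i|$ for all $i$.
Let $\zeta\sim\lambda_{128}$ be independent of it. Then
\[
 \KL{\law(v+\zeta)}{\lambda_{128}}
 \le8\,\E q(v,\eta)+8\KL{\law(\eta)}\gamma+17.
\]
\end{lemma}

\begin{proof}
For $a\in\R$ let $R_a(z)=\exp((|z|-|z-a|)/128)$ be the likelihood ratio
of a shift by $a$. Put $\kappa(a,b)=\log\E R_a(\zeta_1)R_b(\zeta_1)$.
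Suppose $|a|,|b|\le2m$. Since $\E R_a(\zeta_1)=1$ and $R_b\le e^{m/64}$,
we have $\kappa(a,b)\le m/64$. Also $|R_a-1|\le|a|e^{m/64}$, so
\[
 \kappa(a,b)\le\E(R_a-1)(R_b-1)\le|ab|e^{m/32}
 \le b^2e^{-m/8}+a^2e^{3m/16}.
\]
Together these give
\begin{equation}\label{eq:kernel}
 \kappa(a,b)\le b^2e^{-m/8}+\min\{m/64,\ a^2e^{3m/16}\}.
\end{equation}

Let $(v',\eta')$ be an independent copy of $(v,\eta)$. Set
\[
 \Phi=\sum_i\one_{\{|\eta_i'|\ge|\eta_i|\}}
       \min\bigl\{|\eta_i'|/64,\ v_i^2e^{3|\eta_i'|/16}\bigr\},
\]
and define $\Phi'$ by interchanging the two copies. In coordinate $i$
apply \eqref{eq:kernel} with $m=\max\{|\eta_i|,|\eta_i'|\}$, taking $b$
from the copy which attains the maximum. We get
\begin{equation}\label{eq:overlap}
 \sum_i\kappa(v_i,v_i')\le q(v,\eta)+q(v',\eta')+\Phi+\Phi'.
\end{equation}
For fixed $(v,\eta)$, the $i$th summand $\varphi$ of $\Phi$ is a
nondecreasing function of $m=|\eta_i'|$, and
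$e^{2\varphi}\le1+2v_i^2e^{m/4}\one_{\{m\ge|\eta_i|\}}$. By
\eqref{eq:product},
\begin{equation}\label{eq:Phi}
 \int e^{2\Phi}\,\gamma(d\eta')
 \le\prod_i\bigl(1+4v_i^2e^{-|\eta_i|/4}\bigr)\le e^{4q(v,\eta)}.
\end{equation}

Assume first that $q(v,\eta)\le n$ almost surely and
$\law(\eta)\le B\gamma$. Relative entropy is at most the logarithm of the
second moment of the likelihood ratio. Using \eqref{eq:overlap},
$\E e^{\Phi+\Phi'}\le\E e^{2\Phi}$ and \eqref{eq:Phi}, we find
\begin{equation}\label{eq:bounded-case}
 \KL{\law(v+\zeta)}{\lambda_{128}}
 \le\log\E\exp\sum_i\kappa(v_i,v_i')\le6n+\log B.
\end{equation}

In general we may assume that the asserted bound is finite. Let $g$ be
the density of $\law(\eta)$ with respect to $\gamma$, and put
\[
 N=\lceil q(v,\eta)+\log_+g(\eta)\rceil,\qquad p_n=\Prob(N=n).
\]
Conditionally on $N=n$, the bound \eqref{eq:bounded-case} applies with
$B=e^n/p_n$. By convexity,
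\[
 \KL{\law(v+\zeta)}{\lambda_{128}}
 \le7\,\E N+\sum_np_n\log(1/p_n)\le8\,\E N+1.
\]
The last step compares $(p_n)$ with the geometric law $(2^{-n-1})$. It
remains to note that $\E\log_+g(\eta)\le\KL{\law(\eta)}\gamma+1$.
\end{proof}

\begin{proposition}[The noise halves the entropy]\label{prop:destroyed}
There is a universal $M\ge1$ such that, for every admissible $\gamma$ and
every $\nu$ with bounded density with respect to $\gamma$,
\[
 \KL{\nu*w_M}{\gamma*w_M}\le\tfrac12\bigl(\KL\nu\gamma+1\bigr).
\]
\end{proposition}

\begin{proof}
Put $D=\KL\nu\gamma$ and take the coupling of
Corollary~\ref{cor:exchange}. Split $u$ according to which endpoint is
larger:
\[
 v_{0,i}=-u_i\one_{\{|\eta_{0,i}|\ge|\eta_{1,i}|\}},\qquad
 v_{1,i}=u_i\one_{\{|\eta_{0,i}|<|\eta_{1,i}|\}}.
\]
Then $\xi_0+v_0=\xi_1+v_1$. For $j=0,1$, \eqref{eq:exchange-cost} gives
$|v_{j,i}|\le2|\eta_{j,i}|$ and $\E q(v_j,\eta_j)\le2^{11}D$.

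At each end, $\eta_j$ is independent of $\xi_j$. Its conditional law
given $\xi_j$ is therefore $\gamma$ or $\nu$, and has relative entropy at
most $D$. Let $\zeta\sim\lambda_{128}$ be independent of everything.
Conditionally on $\xi_j$, apply Lemma~\ref{lem:hiding} and then
Proposition~\ref{input:talagrand}. Translating by $\xi_j$ and averaging
gives
\[
 \T\bigl(\law(\xi_j+v_j+\zeta),\ \law(\xi_j)*\lambda_{128}\bigr)
 \le C(D+1)\qquad(j=0,1).
\]
The first argument is the same for both values of $j$. Hence, for a
universal $C_1\ge1$,
\begin{equation}\label{eq:smoothed-transport}
 \T(\nu*\lambda_{128},\gamma*\lambda_{128})\le C_1(D+1).
\end{equation}

Put $L=2C_1$. The translate of $\lambda_L$ by $z$ has relative entropy
\[
 \sum_i\bigl(|z_i|/L+e^{-|z_i|/L}-1\bigr)\le\psi(z)/L
\]
with respect to $\lambda_L$. By \eqref{eq:smoothed-transport} and
convexity,
\begin{equation}\label{eq:two-laplace}
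 \KL{\nu*\lambda_{128}*\lambda_L}{\gamma*\lambda_{128}*\lambda_L}
 \le\tfrac12(D+1).
\end{equation}

Finally, let $\omega$ be the density of one coordinate of $w_M$. The
derivatives of $U$ of orders one to four are bounded, so
$|\omega''|\le CM^{-2}\omega$ and $|\omega^{(4)}|\le CM^{-4}\omega$. For a
large universal $M$, the function
\[
 \Bigl(1-128^2\frac{d^2}{dz^2}\Bigr)\Bigl(1-L^2\frac{d^2}{dz^2}\Bigr)\omega
\]
is thus a probability density. One coordinate of $\lambda_L$ has
characteristic function $(1+L^2s^2)^{-1}$. It follows that $w_M$ is the
convolution of $\lambda_{128}*\lambda_L$ with a probability measure. A
further convolution cannot increase the left side of
\eqref{eq:two-laplace}.
\end{proof}

\section{The reduced inequalities}\label{sec:reduced}

We now prove both main estimates with an admissible law in place
of $\mu$.

\subsection{Lipschitz functions}

\begin{theorem}[Entropy of slow perturbations]\label{thm:reduced-entropy}
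Let $\gamma$ be admissible. If $f$ is bounded and $C^1$, with
$|\nabla f|_\infty\le c$ and $|\nabla f|_2^2\le P$, then
$\KL{\gamma_f}\gamma\le CP$.
\end{theorem}

\begin{proof}
Take $c=1/(576M)$, with $M$ from Proposition~\ref{prop:destroyed}, and
put $D=\KL{\gamma_f}\gamma$. That proposition and
Theorem~\ref{thm:retained}, rescaled by $M$, give \eqref{eq:roadmap}.
Hence $D\le CP+2$. To remove the additive constant, apply this bound to
the admissible law $\gamma^{\otimes n}$ and the function
$f(x^1)+\cdots+f(x^n)$. It gives $nD\le CnP+2$. Let $n\to\infty$.
\end{proof}

\subsection{Polynomials}

For $\theta,x\in\R^d$ define
\[
 \Psi(\theta,x)=\sum_i\min\bigl\{4|\theta_ix_i|,\ \theta_i^2e^{|x_i|/4}\bigr\}.
\]

\begin{lemma}\label{lem:Psi}
There is a universal $c_0>0$ such that, if $p\ge1$ and
$\norm\theta_{X,p}\le c_0p$, then $\log\E e^{\Psi(\theta,X)}\le Cp$.
\end{lemma}

\begin{proof}
Let $\Lambda(\theta)=\log\E e^{\ip\theta X}$. This function is
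nondecreasing in each $|\theta_i|$. Put $I=\{i:|\theta_i|>1/64\}$, and
write $\Psi=\Psi_I+\Psi_{I^c}$ accordingly. The signs of $X$ are uniform
given the magnitudes, so
\[
 \E e^{2\Psi_I}\le\E\exp\Bigl(8\sum_{i\in I}|\theta_iX_i|\Bigr)
 \le2^{|I|}e^{\Lambda(8\theta)}.
\]
For $i\notin I$ the $i$th summand $\varphi$ of $\Psi$ is at most
$|X_i|/16$, and $e^{2\varphi}\le1+2\theta_i^2e^{3|X_i|/8}$. By
Lemma~\ref{lem:tails} and \eqref{eq:product},
\[
 \E e^{2\Psi_{I^c}}\le\exp\Bigl(8\sum_{i\notin I}\theta_i^2\Bigr).
\]
Jensen's inequality in the magnitudes, together with $\E|X_i|\ge c$,
gives
\[
 \Lambda(\theta)\ge\sum_i\log\cosh(\theta_i\E|X_i|)
 \ge c\sum_i\min\{\theta_i^2,1\}.
\]
By the Cauchy--Schwarz inequality,
$\log\E e^{\Psi(\theta,X)}\le C\Lambda(8\theta)$. Finally,
Proposition~\ref{input:CW} gives
$\norm{8\theta}_{X,n}\le Cc_0\max\{n,p\}$ for all integers $n\ge1$. For
small $c_0$, summing the exponential series yields
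$e^{\Lambda(8\theta)}\le e^p+1$.
\end{proof}

\begin{theorem}[Polynomials under an admissible law]\label{thm:reduced-poly}
Let $Y$ have an admissible law $\gamma$, and suppose that its magnitudes
have the same joint law as those of $X$. Let $X'\sim\mu$ be independent
of $Y$. For every polynomial $Q$ of degree at most $k$ and every $p\ge1$,
\[
 \norm{Q(Y)-\E Q(Y)}_p\le C_kG_p,\qquad
 G_p=\norm{\ip{\nabla Q(Y)}{X'}}_p.
\]
\end{theorem}

\begin{proof}
We may assume that $Q$ is not constant. Put
\[
 R(x)=\norm{\nabla Q(x)}_{X,p},\qquad
 \theta(x)=c_0p\,\nabla Q(x)/R(x),
\]
with $\theta(x)=0$ when $R(x)=0$. Then $G_p=\norm{R(Y)}_p$. Let $B$ be any
set with $\gamma(B)\ge e^{-p}$. Apply Corollary~\ref{cor:exchange} to
$\nu=\gamma(\,\cdot\,|B)$, for which $D\le p$. We claim that
\begin{equation}\label{eq:claim}
 \Prob\bigl(|Q(\xi_0)-Q(\xi_1)|\le C_kG_p\bigr)\ge4/5.
\end{equation}

Let $T_i=[0,1/4]$ if $|\eta_{0,i}|=m_i$, and $T_i=[3/4,1]$ otherwise. For
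$t\in T_i$ we have $|\eta_{t,i}|\ge m_i-|u_i|/4\ge m_i/2$. Hence, for such
$t$ and every real $s$,
\begin{equation}\label{eq:young}
 |su_i|\le u_i^2e^{-m_i/8}
   +\min\bigl\{4|s\eta_{t,i}|,\ s^2e^{|\eta_{t,i}|/4}\bigr\}.
\end{equation}
The function $t\mapsto\partial_iQ(\xi_t)$ is a polynomial of degree less
than $k$. Its integral over $[0,1]$ is therefore bounded in modulus by
$C_k\int_{T_i}|\partial_iQ(\xi_t)|\,dt$. Using \eqref{eq:young} with
$s=\theta_i(\xi_t)$, we obtain
\begin{align}
 |Q(\xi_0)-Q(\xi_1)|
 &\le C_k\int_0^1\sum_i\one_{T_i}(t)\,|u_i\,\partial_iQ(\xi_t)|\,dt
  \le\frac{C_k}p\,W\sup_{0\le t\le1}R(\xi_t),\label{eq:pathwise}\\
 W&=\sum_iu_i^2e^{-m_i/8}+\int_0^1\Psi(\theta(\xi_t),\eta_t)\,dt.\notag
\end{align}

The function $\Psi(\theta,x)$ depends on $x$ only through its magnitudes,
and $\KL{\pi_t}{\gamma\otimes\gamma}\le p$. By \eqref{eq:DV} and
Lemma~\ref{lem:Psi}, $\E\Psi(\theta(\xi_t),\eta_t)\le Cp$. With
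\eqref{eq:exchange-cost} this gives $\E W\le Cp$. Thus $W\le10Cp$ with
probability at least $9/10$.

Next, $R(\xi_t)$ is the norm of a vector-valued polynomial in $t$. By
Lagrange interpolation,
\[
 \sup_{0\le t\le1}R(\xi_t)\le C_k\max_{0\le l\le k}R(\xi_{l/k}).
\]
Put $K=20(k+1)$. Markov's inequality gives
$\gamma(R>e^KG_p)\le e^{-Kp}$. By \eqref{eq:event},
$\Prob(R(\xi_t)>e^KG_p)\le2/K$ for each $t$. So the maximum above is at
most $e^KG_p$ with probability at least $9/10$. Now \eqref{eq:pathwise}
proves \eqref{eq:claim}.

Let $a$ be a median of $Q(Y)$, and take $B=\{Q>a+C_kG_p\}$ with the
constant of \eqref{eq:claim}. If $\gamma(B)\ge e^{-p}$, then $\xi_0\in B$
almost surely, whereas $Q(\xi_1)\le a$ with probability at least $1/2$.
This contradicts \eqref{eq:claim}. The same applies to $-Q$ and to every
$r\ge p$ in place of $p$. Proposition~\ref{input:CW}, applied to the
log-concave vector $(Y,X')$, gives $G_r\le(Cr/p)^kG_p$. Therefore
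\[
 \Prob\bigl(|Q(Y)-a|>C_k(r/p)^kG_p\bigr)\le2e^{-r}\qquad(r\ge p).
\]
Integration gives $\norm{Q(Y)-a}_p\le C_kG_p$. Replacing the median by
the mean costs a factor of two.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main-proof}

It remains to remove the conditioning on the noisy signs $\sigma$ of
Lemma~\ref{lem:signs}.

\begin{proof}[Proof of Theorem~\ref{thm:two-level}]
Suppose first that $f$ is bounded and $C^1$. Put $D=\KL{\mu_f}\mu$.
Generate $\sigma$ from a vector of law $\mu_f$ by the same rule as
before. Let $g$ be the density of its law with respect to the uniform
measure on the cube, and let $D_0$ be the corresponding relative entropy.
The conditional law of the vector given $\sigma$ is $(\gamma^\sigma)_f$.
The chain rule and Theorem~\ref{thm:reduced-entropy} give
\begin{equation}\label{eq:chain}
 D\le D_0+CP.
\end{equation}

To bound $D_0$, take $F=g^{2/3}$, so that $\norm F_{3/2}=1$. Its
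conditional expectation given the value $x$ of the vector is
\[
 \bar F(x)=\sum_I\widehat F(I)\prod_{i\in I}\rho(x_i).
\]
By unconditionality these terms are orthogonal in $L_2(\mu)$. By
Lemma~\ref{lem:tails} and \eqref{eq:product},
$\E\prod_{i\in I}\rho(X_i)^2\le32^{-|I|}$. Thus \eqref{eq:bonami} gives
$\int\bar F^2\,d\mu\le1$. Jensen's inequality and \eqref{eq:DV} now yield
\[
 \tfrac23D_0\le\tfrac12\int\log\bar F^2\,d\mu_f\le\tfrac12D.
\]
So $D_0\le3D/4$, and \eqref{eq:chain} implies $D\le CP$.

Apply this to $sf$ for $0<s\le1$. As in Herbst's argument,
\[
 \frac d{ds}\Bigl(\frac1s\log\E e^{sf(X)}\Bigr)
 =\frac{\KL{\mu_{sf}}\mu}{s^2}\le CP,
\]
and integration gives \eqref{eq:laplace}. Truncation and mollification
preserve both gradient bounds, so Fatou's lemma extends
\eqref{eq:laplace} to Lipschitz $f$.

For \eqref{eq:two-level}, let $A$ be nonempty. Let $\delta_A$ be the
distance to $A$ in the norm with unit ball $\sqrt p\,B_2^d+pB_1^d$. The
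dual norm is $\sqrt p\,|\cdot|_2+p|\cdot|_\infty$. Hence $f=cp\,\delta_A$
satisfies the hypotheses with $P=c^2p$, and
\[
 \Prob(X\in A)\,\Prob(\delta_A(X)\ge r)
 \le e^{-cpr}\,\E e^{-f(X)}\,\E e^{f(X)}\le e^{-cpr+2Cc^2p}.
\]
For a large universal $r$ the right side is at most $e^{-p}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Put $G=\norm{\ip{\nabla Q(X)}{X'}}_p$ and $F(\sigma)=\E(Q(X)\,|\,\sigma)$.
Apply Theorem~\ref{thm:reduced-poly} to each $\gamma^\sigma$ and average
the $p$th powers. This gives
\begin{equation}\label{eq:conditional}
 \norm{Q(X)-F(\sigma)}_p\le C_kG.
\end{equation}
By \eqref{eq:posterior}, $\widehat F(I)=\E[Q(X)\prod_{i\in I}\rho(X_i)]$.
If $|I|>k$, each monomial of $Q$ omits some variable in $I$, and this
expectation vanishes by unconditionality. So $F$ has degree at most $k$.

Let $\tilde\sigma$ agree with $\sigma$ on the random set $S$, and consist
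of new independent signs elsewhere. Then $(X,\tilde\sigma)$ has the law
of $(X,\sigma)$, and \eqref{eq:conditional} gives
$\norm{F(\sigma)-F(\tilde\sigma)}_p\le C_kG$. Condition on $S$ and
$(\sigma_i)_{i\in S}$, and apply the right inequality of
\eqref{eq:cube-decoupling} to the remaining signs. We obtain
\[
 \Bigl\|\sum_{i\notin S}\sigma_i'\,\partial_iF(\sigma)\Bigr\|_p
 \le C_k\norm{F(\sigma)-F(\tilde\sigma)}_p\le C_kG.
\]
The set $S$ is independent of $(\sigma,\sigma')$. By Jensen's inequality
the indicator of $i\notin S$ may be replaced by its mean, which is
$1-\E|\rho(X_i)|\ge15/16$. The contraction principle for $\sigma'$ then
gives $\norm{\sum_i\sigma_i'\,\partial_iF(\sigma)}_p\le C_kG$. By the left
inequality of \eqref{eq:cube-decoupling}, $\norm{F-\E F}_p\le C_kG$.
Together with \eqref{eq:conditional}, this proves \eqref{eq:poly}.

For fixed $X^1,\ldots,X^j$, the function
$x\mapsto\ip{\nabla^jQ(x)}{X^1\otimes\cdots\otimes X^j}$ is a polynomial
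of degree at most $k-j$. Applying \eqref{eq:poly} to it conditionally,
for $j=1,\ldots,k-1$ in turn, gives \eqref{eq:poly-full}.
\end{proof}

\section{Two consequences}\label{sec:consequences}

\subsection{Infimum convolution and suprema of linear forms}

\begin{corollary}\label{cor:tau}
Let $X$ be as in Theorem~\ref{thm:two-level}, with law $\mu$.
\begin{enumerate}
\item[(i)] For every law $\nu$, $\T(\nu,\mu)\le C\KL\nu\mu$. For every
bounded measurable $f$,
\[
 \E\exp\Bigl(\inf_y\{f(y)+c\psi(X-y)\}\Bigr)\,\E e^{-f(X)}\le1.
\]
\item[(ii)] For every bounded nonempty $T\subset\R^d$ and $p\ge1$,
\[
 \Bigl\|\sup_{t\in T}\ip tX-\E\sup_{t\in T}\ip tX\Bigr\|_p
 \le C\sup_{t\in T}\bigl(\sqrt p\,|t|_2+p|t|_\infty\bigr).
\]
\item[(iii)] If $p\ge1$, $0<\delta\le1$ and $\norm{X_i}_p\ge\delta p$ for
all $i$, then \eqref{eq:LW} holds for this $p$ with constant $C/\delta$.
\end{enumerate}
\end{corollary}

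\begin{proof}
Theorem~\ref{thm:two-level} applies to every power $\mu^{\otimes n}$, and
$\psi\le4p$ on $\sqrt p\,B_2^{dn}+pB_1^{dn}$. So $\mu$ has dimension-free
Gaussian concentration in the metric $\psi(x-y)^{1/2}$. By Gozlan's
theorem~\cite{Gozlan}, this property is equivalent to the quadratic
transport inequality in that metric, which is the first assertion of (i).

Let $g(x)=\inf_y\{f(y)+c\psi(x-y)\}$. The logarithm of the product in (i)
equals
\[
 \int g\,d\mu_g-\int f\,d\mu_{-f}-\KL{\mu_g}\mu-\KL{\mu_{-f}}\mu.
\]
The difference of the integrals is at most $c\T(\mu_g,\mu_{-f})$. For
small $c$ it is thus at most the sum of the two entropies.

For (ii), let $\varphi(x)=\sup_{t\in T}\ip tx$ and let $b$ be the
supremum on the right. Applying \eqref{eq:laplace} to
$\pm cp\,\varphi/b$ gives
$\E\exp(cp|\varphi(X)-\E\varphi(X)|/b)\le2e^{Cp}$, which implies the claim.

For (iii), unconditionality gives
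$\norm t_{X,p}\ge\max_i|t_i|\norm{X_i}_p\ge\delta p|t|_\infty$. Let
$(t_i^*)$ be the decreasing rearrangement of $(|t_i|)$. Jensen's
inequality and the moment estimate for Rademacher sums~\cite{Hitczenko}
give $\norm t_{X,p}\ge c\sqrt p\,(\sum_{i>p}(t_i^*)^2)^{1/2}$. Hence
$\sqrt p\,|t|_2+p|t|_\infty\le(C/\delta)\norm t_{X,p}$, and
\eqref{eq:two-level} applies.
\end{proof}

\subsection{Quadratic forms and polynomial norms}

\begin{corollary}\label{cor:norms}
Let $X$ be unconditional and log-concave, and let $p\ge1$.
\begin{enumerate}
\item[(i)] For every symmetric matrix $A$,
\[
 \norm{\ip{AX}X-\E\ip{AX}X}_p\le C\norm{\ip{AX}{X'}}_p.
\]
\item[(ii)] Let $N$ be a norm on $\R^d$ with dual norm $N_*$. If $N^k$ is
a polynomial for some even $k\ge2$, then
\[
 \norm{N(X)-\E N(X)}_p\le C_k\sup_{N_*(t)\le1}\norm{\ip tX}_p.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) is \eqref{eq:poly} in degree two. For (ii), denote the supremum
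by $s$, and put $Q=N^k$, $a=(\E Q(X))^{1/k}$ and $r=\norm{N(X)-a}_{pk}$.
Since $N_*(\nabla Q)\le kN^{k-1}$, inequality \eqref{eq:poly} gives
\[
 \norm{Q(X)-a^k}_p\le C_ks\,(a+r)^{k-1}.
\]
Both $|N-a|^k$ and $a^{k-1}|N-a|$ are at most $|Q-a^k|$. If $r\ge a$, the
first bound gives $r\le C_ks$. If $r<a$, the second gives
$\norm{N(X)-a}_p\le C_ks$. In both cases $a$ may be replaced by
$\E N(X)$ at the cost of a factor of two.
\end{proof}

Part (ii) is the centered comparison of weak and strong moments proposed
in~\cite{LW}, for this class of norms. The class contains all
finite-dimensional subspaces of $L_k$ and of the Schatten class $S_k$,
for even $k$. The norm need not be unconditional.

\section{Remarks on the argument}\label{sec:remarks}

The exchange step has a short infinitesimal form. Let $Y,Y'$ be
independent with density $e^{-V}$, where $V$ is smooth and $\nabla^2V$ is
positive definite. Exchangeability gives
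$\Var\E(f(Y)\,|\,Y+Y')\le\frac12\Var f(Y)$, a case of the theorem of
Dembo, Kagan and Shepp~\cite{DKS}. Given the sum, the potential of $Y$
has Hessian at least $\nabla^2V(Y')$, and $Y'$ is independent of $Y$. The
Brascamp--Lieb inequality therefore yields
\[
 \Var f(Y)\le2\,\E\ip{B\nabla f(Y)}{\nabla f(Y)},\qquad
 B=\E\bigl[(\nabla^2V(Y))^{-1}\bigr].
\]
Only the mean of the inverse Hessian enters. This explains why the very
weak convexity in \eqref{eq:A1} is enough.

Conditioning on a noisy observation and comparing entropies before and
after follows the pattern of the localization schemes of Chen and
Eldan~\cite{ChenEldan}. Displacement convexity of conditional laws is
also used by Zhang~\cite{Zhang}, with a different conditioning.

Unconditionality enters through the noisy signs and the joint tails.
Observing $\sigma$ creates convexity, leaves the law of the magnitudes
unchanged, and reveals at most three quarters of the entropy. For a
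general log-concave vector we have no substitute for the last two
properties.

The product structure of the noise is used in Lemma~\ref{lem:hiding} and
Theorem~\ref{thm:retained}. It is the reason that
Theorem~\ref{thm:two-level} involves the exponential centroid body. To
prove \eqref{eq:LW} for all unconditional vectors along these lines, one
would need a noise which satisfies both estimates and has the joint
tails of $X$.

\end{document}
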